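# Jónsson Lie algebras and simple Lie algebras with prescribed derivations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B$ and $D$ be Lie algebras of at most countable dimension over a countable field. We embed $B$ in a simple two-generated Lie algebra $L$ in which every proper subalgebra of dimension at least two lies in $B$. In characteristic 0 we can also require that the outer derivation algebra of $L$ be $D$. By iteration we obtain a simple Lie algebra of dimension $\aleph_1$ which satisfies the minimal condition and whose proper subalgebras all have at most countable dimension. The method also disproves the Avramov–Félix conjecture for spaces of finite type and finite rational category.

## 1. Introduction

Block [B], Dokovic and Zhao [DZ] and Xu [Xu] constructed large families of infinite-dimensional simple Lie algebras. For one of these families, Su [S] computed the derivation algebras and used them to find the isomorphism classes. Behind such work lies a general question: what does simplicity force on the derivations and subalgebras of an infinite-dimensional Lie algebra?

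We shall show that over a countable field both can be prescribed, even with two generators. Throughout, $\mathbb F$ is the ground field, and "countable" includes "finite".

**Theorem 1.1.** *Let $\mathbb F$ be countable, and let $B,D$ be Lie algebras of countable dimension over $\mathbb F$. There is a simple Lie algebra $L$ with an action of $D$ by derivations, containing $B$ as a subalgebra of infinite codimension, such that:*

*(i) any two linearly independent elements of $L$, not both in $B$, generate $L$;*

*(ii) if $\operatorname{char}\mathbb F=0$, then $\operatorname{Der}L\cong D\ltimes L$, so that $\operatorname{Der}L/\operatorname{ad}L\cong D$.*

In characteristic 0 the algebra $L$ determines $D$, and it determines $B$ when $\dim B\ge2$. A structure space for the two-generated simple Lie algebras would thus have to account for all Lie algebras of countable dimension.

Since $B$ is arbitrary, the construction can be repeated transfinitely. A *Jónsson* Lie algebra is an infinite-dimensional one whose proper subalgebras all have smaller dimension.

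**Theorem 1.2.** *Over every countable field there is a simple Jónsson Lie algebra of dimension $\aleph_1$. Its proper subalgebras of dimension at least two form a well-ordered chain of type $\omega_1$. In particular, the minimal condition on subalgebras implies neither finite generation nor countable dimension.*

**Theorem 1.3.** *Over every countable field there is an infinite-dimensional graded Lie algebra $\Gamma$ of global dimension two, generated by two elements of degree one, in which no two homogeneous elements freely generate a free subalgebra.*

Take $\mathbb F=\mathbb Q$ and double the degrees. By Quillen's realization theorem, $\Gamma$ is the rational homotopy Lie algebra of a simply connected space of finite type. The rational category of a space is at most the global dimension of this Lie algebra [FHT, §35]. The conjecture of Avramov and Félix [Av; FHT, §39] predicts a free graded subalgebra on two generators in the homotopy Lie algebra of a rationally hyperbolic space. It therefore fails for spaces of finite type and finite rational category. We make no claim about finite complexes or local rings.

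The models for Theorems 1.1 and 1.2 come from group theory: Olshanskii's monsters [Ol], Shelah's Jónsson group [Sh], Obraztsov's embedding theorem [Ob], and the realization of outer automorphism groups in [BW]. Embeddings in simple Lie algebras go back to Bokut [Bo], without control of the subalgebras. Chain conditions are studied in [AS]. The case $B=0$ of (i) is the Lie analogue of a Tarski monster, asked for in [Z1, Z2]. Mathieu [M] recently showed that Noetherian Lie algebras are towers built from simple ones, where the deeper floors must have outer derivations. Theorem 1.1 with $B=0$ gives simple Noetherian algebras with any prescribed countable-dimensional algebra of outer derivations.

All three theorems follow from Theorem 4.1, which replaces small cancellation theory and holds over any field. Countability is used only to list the relations in Section 5. We do not know whether Theorems 1.1–1.3 hold over uncountable fields.

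Section 2 concerns modules over Lie algebroids, and inert elements in the sense of Anick [A], Labute [La] and Halperin and Lemaire [HL]. In Section 3 we shall degenerate a graded Lie algebra along a generic hyperplane of generators. This is used in Section 4 to add one relation, and in Section 5 to prove the main theorems.

## 2. Regular modules and inert elements

Let $K\supset\mathbb F$ be a field. A *Lie algebroid* over $K$ is a $K$-space $P$ with an $\mathbb F$-Lie bracket and a $K$-linear Lie homomorphism $P\to\operatorname{Der}_{\mathbb F}K$, the *anchor*, such that
$$[p,\alpha q]=\alpha[p,q]+p(\alpha)q\qquad(\alpha\in K).$$
Its enveloping algebra $U(P)$ is generated by $K$ and $P$, with $p\alpha-\alpha p=p(\alpha)$. By Rinehart's PBW theorem [R], the graded algebra of $U(P)$ for the order filtration is the symmetric algebra $S(P)$. So $U(P)$ is a domain.

A $P$-module is a left $U(P)$-module. The field $K$ is one, and $P$ acts on tensor products over $K$ by the Leibniz rule. We write $T(E)$ and $\operatorname{Lie}(E)$ for the tensor algebra and the free Lie algebra on a $K$-space $E$.

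An *extension of scalars* is a field $K'\supset K$ with a $K$-linear Lie homomorphism $P\to\operatorname{Der}_{\mathbb F}K'$ extending the anchor. Then $P_{K'}=K'\otimes P$ is an algebroid over $K'$, and $U(P_{K'})=K'\otimes U(P)$.

A module is *torsion-free* if $fm=0$ implies $f=0$ or $m=0$. We call $M$ *regular* if $M\otimes_KR$ is torsion-free over $U(P_{K'})$ for every extension of scalars $K'$ and every $P_{K'}$-module $R$. We call $M$ *power-regular* if $M^{\otimes r}$ is regular for some $r\ge1$.

**Lemma 2.1.** *(a) Both classes are closed under extension of scalars, submodules, extensions of modules, and tensor products with arbitrary modules.*

*(b) Suppose that $M$ is the union of subspaces $0=M_{-1}\subset M_0\subset\cdots$ with $PM_i\subset M_{i+1}$, and that $\operatorname{gr}M$ is torsion-free over $S(P)$. Then $M$ is regular. In particular, free modules are regular.*

*(c) If $M$ is power-regular and $0\ne p\in P$, then $p$ stabilizes no nonzero finite-dimensional $K$-subspace of $M$.*

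*Proof.* In (a), only extensions of power-regular modules need comment. Let $M_1\subset M$, with $M_1^{\otimes r}$ and $(M/M_1)^{\otimes r}$ regular. Then $M^{\otimes2r}$ has a finite filtration in which each quotient has one of these as a tensor factor.

For (b), filter $M\otimes R$ by the $M_i\otimes R$. The graded module is a direct sum of copies of $K'\otimes\operatorname{gr}M$, which is torsion-free over $K'\otimes S(P)$.

For (c), the top exterior power of such a subspace gives a tensor $w\ne0$ with $pw=\alpha w$. Then $(p-r\alpha)w^{\otimes r}=0$ for all $r$, a contradiction. ∎

For a $P$-module $Y$, put
$$P^\sharp=P\ltimes(\operatorname{Lie}(Y)\times KX),\qquad [P,X]=0,\tag{2.1}$$
where $Y$ and $X$ have zero anchor. Then $U(P^\sharp)=K[X]\otimes T(Y)\otimes U(P)$.

**Lemma 2.2.** *Let $M=K[X]\otimes\bigoplus_{b\ge0}M_b$ be a $P^\sharp$-module with $PM_b\subset M_b$ and $YM_b\subset M_{b+1}$, where $X$ acts on the first factor. Assume that $M$ is power-regular over $P$, and that the following holds for every extension $K'$ and every regular $P_{K'}$-module $R$:*

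$(*)$ *If $0\ne m\in M_b\otimes R$, if $t_1,\dots,t_s\in Y^{\otimes a}$ are linearly independent, and if $f_1,\dots,f_s\in U(P_{K'})$ are nonzero, then $\sum_k(t_k\otimes1)(f_km)\ne0$.*

*Then $M$ is power-regular over $P^\sharp$. In particular, if $Y_1$ is power-regular over $P$, then $U(P^\sharp)\otimes_{U(P)}Y_1$ is power-regular over $P^\sharp$.*

*Proof.* Let $M^{\otimes r}$ be regular over $P$, and let $R_0$ be a module over an extension $P^\sharp_{K'}$. Then $R=M^{\otimes r}\otimes R_0$ is regular over $P_{K'}$.

Give $M\otimes R$ the bidegree of its first factor, and order bidegrees lexicographically. A nonzero element of $M\otimes R$ has a leading component $X^{i'}m$ with $m\in M_b\otimes R$. A nonzero element of $U(P^\sharp_{K'})$ has a leading part $X^i\sum t_kf_k$. The leading component of their product is $X^{i+i'}\sum(t_k\otimes1)(f_km)$, which is nonzero by $(*)$. Thus $M^{\otimes(r+1)}$ is regular over $P^\sharp$.

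For the induced module we have $M_b=Y^{\otimes b}\otimes Y_1$. The sum in $(*)$ is then $\sum t_k\otimes f_km$, and each $f_km$ is nonzero because $R$ is regular. ∎

Let $z$ be an element with zero anchor in an algebroid $G$, and let $U=U(G)$. The ideal generated by $z$ is $(z)=U\cdot z$, where the dot denotes the adjoint action. For $f\in U$, put
$$q(f)=(f\cdot z)f\in U.$$
Then $q(f)\cdot z=[f\cdot z,f\cdot z]=0$. We call $z$ *inert* if its annihilator in $U$ is the $K$-span $Q$ of the elements $q(f)$. Note that $Q$ contains the polarizations $(f\cdot z)g+(g\cdot z)f$.

A *filtration* of $G$ is an exhaustive chain of $K$-subspaces $0=F_{-1}\subset F_0\subset\cdots$ with $[F_i,F_j]\subset F_{i+j}$. It induces a filtration $F_nU$. The algebroid $\operatorname{gr}G$ has zero anchor in positive degrees. The *top* of $u\in F_n\setminus F_{n-1}$ is its class $\bar u\in F_n/F_{n-1}$. For a multihomogeneous Lie polynomial $w$ over $\mathbb F$,
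$$w(\bar u_1,\dots,\bar u_s)\ne0\ \Longrightarrow\ w(u_1,\dots,u_s)\text{ is nonzero and has this top.}\tag{2.2}$$

**Lemma 2.3.** *(a) Let $z$ have degree $d\ge1$ in a filtered algebroid $G$, and let $\bar z$ be inert in $\operatorname{gr}G$. Then $z$ is inert, and*
$$(z)\cap F_n=F_{n-d}U\cdot z,\qquad\operatorname{gr}(G/(z))=(\operatorname{gr}G)/(\bar z).\tag{2.3}$$
*Moreover, if $f\in F_{d-1}U$ and $f\cdot z\in F_{d-1}$, then $f=0$.*

*(b) If $z$ acts trivially on an extension $K'$ and is inert in $G_{K'}$, then it is inert in $G$.*

*(c) If $G=P\ltimes\operatorname{Lie}(E)$ and $z\in E$ has zero annihilator in $U(P)$, then $z$ is inert.*

*Proof.* (a) Suppose that $f\in F_nU$ and $f\cdot z\in F_{n+d-1}$. Represent the class of $f$ by an element of degree $n$ in $U(\operatorname{gr}G)$. This element kills $\bar z$, so it is a combination of values and polarizations of $q$ at homogeneous elements. Lifting these gives
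$$f\in(Q\cap F_nU)+F_{n-1}U.$$
For $n<d$ there are no such terms, so $f\in F_{n-1}U$. All the assertions follow by lowering $n$ repeatedly.

(b) Both $Q$ and the annihilator of $z$ commute with extension of scalars.

(c) For $u\in G$, the element $uq(f)$ is the polarization of $q$ at $(uf,f)$. So $Q$ is a left ideal. The formula $[f,g]=(f\cdot z)g$ makes $U/Q$ a Lie algebra over $K$, and $U/Q\to J=(z)$ is a central extension. It splits, because $J$ is a subalgebra of $\operatorname{Lie}(E)$ and hence free.

It remains to compare abelianizations. Put $E_0=U(P)z$. The abelianization of $U/Q$ is $U/JU=T(E/E_0)\otimes U(P)$. That of $J$ is $T(E/E_0)\otimes E_0$, by Lazard elimination. The induced map $t\otimes f\mapsto t\otimes fz$ is bijective, so $U/Q\cong J$. ∎

## 3. Degeneration along a generic hyperplane

By a *graded algebroid* we shall mean $G=P\oplus I$, where $P=G^0$ and $I=\bigoplus_{\ell\ge1}G^\ell$. We require that $I$ have zero anchor and be generated by $E=G^1\ne0$. We call $\ell$ the *length*. If $I=\operatorname{Lie}(E)$, we say that $G$ is of *free type*.

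We construct a new graded algebroid $G^\sharp$ in three steps.

*Step 1.* Let $K'$ be the fraction field of $S(E)$. Then $G$ acts on $K'$ through $P$, and we pass to $G_{K'}$. The inclusion $E\subset K'$ extends to a module homomorphism
$$\lambda:E_{K'}\to K'.$$
Its kernel $Y$ is a $P_{K'}$-submodule of codimension one. Choose $X\in E_{K'}$ with $\lambda(X)=1$. Then $[P,X]\subset Y$.

*Step 2.* Let $F$ be the filtration of $G_{K'}$ obtained by giving $P_{K'}$ and $Y$ degree 0, and $X$ degree 1. Thus $F_0=P_{K'}\oplus\langle Y\rangle$, where $\langle Y\rangle$ is the subalgebra generated by $Y$. This filtration does not depend on the choice of $X$. We pass to $\operatorname{gr}^FG_{K'}$, which is graded by length and by $X$-degree.

*Step 3.* Let $N$ be the ideal spanned by the components of length at least 2 and positive $X$-degree. Let $N^r$ be its lower central series, with $N^1=N$ and with $N^r$ the whole algebroid for $r\le0$. Put
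$$G^\sharp=\bigoplus_{r\ge0}N^r/N^{r+1},$$
with $r$ as the new length. This step is also of the form $\operatorname{gr}$ in the sense of Section 2: take as the $m$-th term of the filtration the sum over $\ell$ of the length $\ell$ parts of $N^{\ell-m}$.

Write $G^\sharp=P^\sharp\oplus I^\sharp$ and $E^\sharp=N/N^2$. Note that $G^\sharp$ is still graded by the old length as well.

Taking tops twice assigns to each nonzero homogeneous $u\in G$ a nonzero homogeneous $\tau u\in G^\sharp$. We have
$$\tau p=p\quad(p\in P),\qquad\tau e=\lambda(e)X\in P^\sharp\setminus P_{K'}\quad(e\in E).\tag{3.1}$$
Since $[X,X]=0$, we also have
$$u\in G^\ell\setminus\langle Y\rangle,\ \ell\ge2\ \Longrightarrow\ \tau u\in I^\sharp\text{ has length less than }\ell.\tag{3.2}$$

Let
$$s_r(e_1,\dots,e_r;e_0)=\sum_\pi\operatorname{sgn}(\pi)\,[e_{\pi1},[\dots,[e_{\pi r},e_0]\dots]]$$
be the standard Lie polynomial. We write $y_1\wedge\dots\wedge y_r$ for the alternating sum of the tensors $y_{\pi1}\otimes\dots\otimes y_{\pi r}$.

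**Lemma 3.1.** *Let $G$ be of free type, with $\dim E\ge2$.*

*(a) $G^\sharp$ is of free type, $P^\sharp$ is given by (2.1) over $K'$, and*
$$E^\sharp=U(P^\sharp)\otimes_{U(P_{K'})}Y=K'[X]\otimes T(Y)\otimes Y,$$
*where $y\in Y$ stands for the class of $[X,y]$.*

*(b) If $u=\sum[a_k,b_k]\ne0$ with $a_k,b_k\in E$, then $\tau u=\sum(\lambda(a_k)b_k-\lambda(b_k)a_k)\in Y\subset E^\sharp$.*

*(c) Let $r$ be even, let $e_1,\dots,e_r\in E$ be independent, and let $0\ne e_0\in E$. Put $y_k=e_k-\lambda(e_k)\lambda(e_1)^{-1}e_1$. Then*
$$\tau s_r(e_1,\dots,e_r;e_0)=-\lambda(e_0)\lambda(e_1)\,X(y_2\wedge\dots\wedge y_r)\in E^\sharp.$$

*Proof.* (a) Here $N$ is the kernel of $\operatorname{Lie}(Y\oplus K'X)\to H=\operatorname{Lie}(Y)\times K'X$. It is free, so $I^\sharp=\operatorname{Lie}(N/N^2)$. The Magnus embedding identifies $N/N^2$ with the kernel of the multiplication map $U(H)\otimes(Y\oplus K'X)\to U(H)$. Reduction modulo $X$ shows that this kernel is freely generated by the elements $X\otimes y-y\otimes X$, with $y$ in a basis of $Y$.

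(b) The displayed element is the component of $X$-degree one. It is nonzero because the values of $\lambda$ on a basis of $E$ are linearly independent over $K$.

(c) Take $X=e_1/\lambda(e_1)$. By alternation, the component of highest $X$-degree is $\lambda(e_0)\lambda(e_1)s_r(X,y_2,\dots,y_r;X)$. The terms with the alternated $X$ in position $r$ vanish. Since $X$ commutes with $Y$ on $E^\sharp$, the terms with $X$ in position $i<r$ add up to $(-1)^iX(y_2\wedge\dots\wedge y_r)$. Finally, $\sum_{i=1}^{r-1}(-1)^i=-1$. ∎

For a $K$-linear functional $\varphi$ on $E$, let $\partial_\varphi$ be the $K$-derivation of $K'$ extending $\varphi$. These derivations commute. They act through the first factor on any space $K'\otimes_KW$, and they kill $W$.

Put $G_0=G$ and $G_{j+1}=G_j^\sharp$. Write $K_j,P_j,I_j,E_j$ for the data of $G_j$, and $\tau_j$ for the iterated top map from $G$ to $G_j$. We call $G$ *admissible* if $G_j$ is of free type for all large $j$, and every $G_j$ satisfies:

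- **(A1)** $E$ is power-regular, and $\dim E\ge2$.
- **(A2)** $[a,b]\ne0$ for independent $a,b\in E$.
- **(A3)** No nonzero element of $\langle Y\rangle\subset K'\otimes I$ is killed by all the $\partial_\varphi$.

Condition (A3) gives $I\cap\langle Y\rangle=0$. So (3.2) then applies to every nonzero element of length at least 2.

An algebroid of free type satisfying (A1) is admissible. Indeed, (A1) passes to $G^\sharp$ by Lemmas 2.2 and 3.1, and (A2) is clear. For (A3), the contraction of $w\in\operatorname{Lie}(Y)$ with $\lambda$ in the last tensor slot is zero. If $\partial_\varphi w=0$, differentiating shows that its contraction with $\varphi$ is zero. If this holds for all $\varphi$, then $w=0$.

**Lemma 3.2.** *Let $G$ be admissible. If $u\in I_j$ and $v\in G_j$ are homogeneous and linearly independent, then $[v,u]\notin K_ju$.*

*Proof.* If $v\in I_j$, comparison of lengths shows that we need only prove $[v,u]\ne0$.

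Suppose first that $G_j$ is of free type. Independent elements of a free Lie algebra do not commute. For $v\in P_j$, apply Lemma 2.1(c) to a tensor power of $E_j$.

Now use descending induction on $j$. If both lengths are at most one, use Lemma 2.1(c) or (A2). Otherwise, interchanging $u$ and $v$ if necessary, we can suppose that $u$ has length at least 2. Then $\tau u\in I_{j+1}$.

If $v\in P_j$ and $[v,u]=\alpha u$, then $[v,\tau u]=\alpha\tau u$, contrary to the inductive assumption.

If $v\in I_j$ and $[v,u]=0$, then $u$ commutes with all $v-\alpha u$ for $\alpha\in K_{j+1}$. In each of Steps 2 and 3 we can subtract a multiple of the first element from the second so that their tops are independent. This gives a homogeneous element of $G_{j+1}$ which is independent of $\tau u$ and commutes with it, again a contradiction. ∎

## 4. Adding one relation

**Theorem 4.1.** *Let $G$ be an admissible graded Lie algebra over any field $\mathbb F$, and let $n\ge1$. Let $a\in I$ and $b\in G$ be homogeneous and linearly independent. There is a multihomogeneous Lie polynomial $w$ such that $z=w(a,b)$ is inert, has length greater than $n$, and $G/(z)$ is admissible. Moreover, $H_i((z),\mathbb F)=0$ for $i\ge2$.*

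*Proof.* Call an element of $G_j$ *attainable* if it has the form $\tau_j(w(a,b))$ with $w$ multihomogeneous. By (2.2), a nonzero value of a multihomogeneous polynomial at attainable elements is attainable. We proceed by a number of claims.

**Claim 1.** *Every $I_j$ contains an attainable element.*

Suppose that $u\in I_j$ and $v\in G_j$ are attainable and independent, as $a,b$ are for $j=0$. By Lemma 3.2, $u_1=[v,u]$ is independent of $u$. The elements $[u,u_1]$ and $[u,[u,u_1]]$ are then nonzero, and their lengths are distinct and at least 2. So their images under $\tau$ lie in $I_{j+1}$ and are independent. The claim follows by induction.

**Claim 2.** *For some $j\ge n$ with $G_j$ of free type, there are attainable elements $p_{ik}\in P_j$ $(1\le i\le4,\ 1\le k\le3)$ and $c\in E_j$ such that the $p_{ik}$ are linearly independent and $c$ has zero annihilator in $U(P_j)$.*

By (3.2), repeated application of $\tau$ takes an attainable element of positive length to one of length one. By (3.1), one more application gives an element of length zero outside the span of all earlier ones. Doing this twelve times gives the $p_{ik}$.

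In the same way we obtain an attainable $c_0\in E_h$, where $h\ge n$ is a later index with $G_h$ of free type. Choose an even $r$ with $E_h^{\otimes(r-1)}$ regular. By Lemma 2.1(c), the elements $e_k=p_{11}^{k-1}c_0$ $(1\le k\le r)$ are independent. Put $j=h+1$ and
$$c=\tau s_r(e_1,\dots,e_r;c_0).$$
By Lemma 3.1(c), $c=X\omega$ with $0\ne\omega\in Y^{\otimes(r-1)}$. A bihomogeneous element $X^i\sum t_kf_k$ of $U(P_j)$ sends $c$ to $X^{i+1}\sum t_k\otimes f_k\omega$. This is nonzero, since $Y^{\otimes(r-1)}$ is torsion-free. This proves Claim 2.

Now put $K=K_{j+1}$. Let $P,E$ be obtained from $P_j,E_j$ by extending scalars to $K$, and let $U=U(P)$. Let $\lambda,Y,X$ be the data defining $G_{j+1}$. Put
$$y_{ik}=p_{ik}c-\frac{\lambda(p_{ik}c)}{\lambda(c)}c,\qquad v_i=y_{i1}\wedge y_{i2}\wedge y_{i3}\in Y^{\otimes3},$$
and let $\Lambda$ be the submodule of $E_{j+1}$ generated by $v_1,\dots,v_4$.

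**Claim 3.** *$\Lambda$ is free on $v_1,\dots,v_4$, and $E_{j+1}/\Lambda$ is power-regular over $P_{j+1}$.*

Put $C=Uc\cong U$, $V=\sum Uv_i\subset C^{\otimes3}$ and $S=S(P)$. Filter $C^{\otimes3}$ by total order. Its graded module is $S^{\otimes3}$, a polynomial ring in three sets of variables $\xi,\eta,\theta$. The ring $S$ acts through $\zeta=\xi+\eta+\theta$, and we use $\zeta,\eta,\theta$ as coordinates. The symbol of $v_i$ is
$$\Delta_i=\det\begin{pmatrix}\zeta_{i1}&\zeta_{i2}&\zeta_{i3}\\ \eta_{i1}&\eta_{i2}&\eta_{i3}\\ \theta_{i1}&\theta_{i2}&\theta_{i3}\end{pmatrix},\tag{4.1}$$
where the subscript $ik$ refers to $p_{ik}$.

In $\sum g_i(\zeta)\Delta_i$, the coefficients of $\eta_{i2}\theta_{i3}$ and $\eta_{i1}\theta_{i2}$ are $g_i\zeta_{i1}$ and $g_i\zeta_{i3}$. So the $\Delta_i$ are independent over $S$. Also, an irreducible polynomial in $\zeta$ dividing the sum divides every $g_i$, so $S^{\otimes3}/\sum S\Delta_i$ is torsion-free. Hence $V$ is free on the $v_i$, we have $\operatorname{gr}V=\sum S\Delta_i$, and $C^{\otimes3}/V$ is regular by Lemma 2.1(b).

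The module $E^{\otimes3}/C^{\otimes3}$ has a finite filtration whose quotients have $E$ or $C$ as a tensor factor. By Lemma 2.1(a), $E^{\otimes3}/V$ and its submodule $Z=Y^{\otimes3}/V$ are power-regular.

It follows that $\Lambda=K[X]\otimes T(Y)\otimes V$ is free on the $v_i$. Moreover $E_{j+1}/\Lambda=K[X]\otimes\bigoplus M_b$, with
$$M_1=Y,\qquad M_2=Y^{\otimes2},\qquad M_b=Y^{\otimes(b-3)}\otimes Z\quad(b\ge3).$$
This module is power-regular over $P$. It remains to check condition $(*)$ of Lemma 2.2, whose notation we use.

Each $f_km$ is nonzero, since $R$ is regular. If $b\ge3$ or $a+b\le2$, then $Y^{\otimes a}\otimes M_b=M_{a+b}$, and $(*)$ holds.

Suppose that $b\le2$, $a+b\ge3$, and $(*)$ fails. Contract the first $a+b-3$ slots of $\sum t_k\otimes f_km$ with a suitable functional. This gives
$$0\ne\omega\in\bigl(Y^{\otimes(3-b)}\otimes U(P_{K'})m\bigr)\cap(V\otimes R).\tag{4.2}$$
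Put $C_0=C\cap Y$, so that $V\subset C_0^{\otimes3}$. By (4.2), $fm\in C_0^{\otimes b}\otimes R$ for some $f\ne0$. The module $(Y^{\otimes b}/C_0^{\otimes b})\otimes R$ is torsion-free because $R$ is regular. Therefore $m\in C_0^{\otimes b}\otimes R$.

Take symbols $\sigma$ for the total order, with $R$ in order zero. Since $c\notin Y$, the symbol $\sigma(m)$ has positive degree. Write $\omega=\sum t'_k\otimes f'_km$, where the $t'_k\in C^{\otimes(3-b)}$ have independent symbols. We see that $\sigma(\omega)$ is a polynomial multiple of $\sigma(m)$.

Apply a $K'$-linear functional on $R$ which does not kill $\sigma(\omega)$. We obtain a nonzero polynomial
$$\Omega=\sum g_i(\zeta)\Delta_i$$
with a nonconstant factor $g(\eta,\theta)$ that does not involve $\zeta$. Over $K'(\zeta)$, the polynomial $\Omega$ is a nonzero alternating bilinear form in $\eta,\theta$. Such a form is irreducible, since it is not a product of a linear form in $\eta$ and one in $\theta$. So $\Omega=g_0(\zeta)g(\eta,\theta)$. But $\Omega$ vanishes at $\eta=\zeta$, by (4.1). Hence $g=0$, a contradiction. This proves Claim 3.

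We can now define $z$. Put $\pi_i=p_{i1}p_{i2}p_{i3}$, and
$$c_1=\pi_2\pi_3c,\qquad c_2=\pi_1\pi_4c,\qquad c_3=c_4=c.$$
By Lemma 3.1(c),
$$u_i:=\tau s_4(c,p_{i1}c,p_{i2}c,p_{i3}c;c_i)=\gamma_iXv_i\qquad\text{with }\gamma_i\in K\setminus\{0\}.$$
These four elements of $E_{j+1}$ are independent over $U(P_{j+1})$. Both terms of
$$u=[u_1,u_4]+[u_2,u_3]\tag{4.3}$$
come from expressions of degree one in each $p_{ik}$ and of degree ten in $c$. So $u$ is attainable, say $u=\tau_{j+1}z$ with $z=w(a,b)$. By (3.2), the length of $z$ is at least $j+3>n$.

**Claim 4.** *The element $y=\tau u\in E_{j+2}$ has zero annihilator in $U(P_{j+2})$, and $E_{j+2}/U(P_{j+2})y$ satisfies (A1).*

Let $K',\lambda',Y'$ be the data defining $G_{j+2}$. Let $U',E',\Lambda'$ be obtained from $U(P_{j+1}),E_{j+1},\Lambda$ by extending scalars to $K'$. By Lemma 3.1(b),
$$y=\sum_i\alpha_iXv_i\in Y',\qquad\alpha_1=-\gamma_1\lambda'(u_4),\quad\alpha_4=\gamma_4\lambda'(u_1).$$
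The element $X\in P_{j+1}$ kills $K$, but acts nontrivially on $K'$. We use this to split off $y$, in the manner of Stafford's work on unimodular elements [St].

Define a module map $\rho:\Lambda'\to U'$ by $v_1\mapsto\alpha_1^{-1}$, $v_4\mapsto-\alpha_4^{-1}$ and $v_2,v_3\mapsto0$. Then
$$\rho(y)=\alpha_1X\alpha_1^{-1}-\alpha_4X\alpha_4^{-1}=\frac{\lambda'(Xu_1)}{\lambda'(u_1)}-\frac{\lambda'(Xu_4)}{\lambda'(u_4)}.$$
The elements $u_1,Xu_1,u_4,Xu_4$ are linearly independent over $K$, so their images under $\lambda'$ are algebraically independent. Thus $\rho(y)$ is a nonzero scalar.

Hence $y$ has zero annihilator in $U'$, and $\Lambda'=U'y\oplus\ker\rho$. In particular, $\Lambda'/U'y$ is regular and infinite-dimensional. By Claim 3, $E'/U'y$ is power-regular. So is its nonzero submodule $Y'/U'y$. The claim follows by inducing to $P_{j+2}$ and using Lemma 2.2.

By Lemma 2.3(c), $y$ is inert in $G_{j+2}$. Going back through Steps 3, 2, 1 with Lemma 2.3(a) and (b), we find that $z$ and all its intermediate tops are inert.

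For $i\le j+1$ the element $\tau_iz$ has length at least 2, so factoring it out does not change $E_i$. The filtrations of Steps 2 and 3 on the quotient are therefore the induced ones. By (2.3),
$$(G/(z))_i=G_i/(\tau_iz)\qquad(i\le j+2).\tag{4.4}$$
For $i=j+2$ this algebroid is of free type and satisfies (A1), so it is admissible. At the earlier indices (A1) is unchanged. We must check (A2) and (A3) there.

**Claim 5.** *The quotient (4.4) satisfies (A2) and (A3) for $i\le j$.*

Here $\tau_iz$ has length at least 3, which gives (A2). Since $\tau_{i+1}z$ has length at least 2, the $X$-degree of $\tau_iz$ in Step 2 is at least 2. By (2.3), the ideal $K_{i+1}\otimes(\tau_iz)$ meets $F_1$ trivially.

Let $h\in\langle Y\rangle$, formed at index $i$, have an image in the quotient killed by all $\partial_\varphi$. Each $\partial_\varphi h$ lies in $F_1$ and in this ideal, so it is zero. By (A3) for $G_i$, we get $h=0$.

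**Claim 6.** *The quotient (4.4) satisfies (A2) and (A3) for $i=j+1$.*

In this claim write $E=E_{j+1}$ and $U=U(P_{j+1})$. The positive part of the quotient is $\operatorname{Lie}(E)/(\Sigma)$, where $\Sigma=U\cdot u\subset E\otimes E$.

For $f\ne0$, the tensor $f\cdot u$ has nonzero components in the four blocks
$$Uu_1\otimes Uu_4,\quad Uu_4\otimes Uu_1,\quad Uu_2\otimes Uu_3,\quad Uu_3\otimes Uu_2.$$
So it has rank at least 4, whereas the bracket of two independent elements of $E$ has rank 2. This gives (A2).

Let $A=T(E)/(\Sigma)$, the enveloping algebra of $\operatorname{Lie}(E)/(\Sigma)$. Multiplication gives an exact sequence
$$A\otimes\Sigma\to A\otimes E\to A_+\to0.$$
For a functional $\varphi$ on $E$, let $\varphi_*:A\otimes E\to A$ be the contraction. We use the same symbol for the composite map on $A\otimes\Sigma$.

Choose functionals $\varphi_1,\varphi_2,\varphi_3$ on $E$ such that $\varphi_i(fu_i)=f(1)\in K$ for $f\in U$, and $\varphi_i(Uu_k)=0$ for $k\ne i$. On $\bigoplus Uu_k$ they are module maps. They therefore contract $f\cdot u$ to $-fu_4$, $-fu_3$ and $fu_2$ respectively.

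In particular, $\Sigma$ has a basis of elements
$$u_1e-eu_1+(\text{terms in }\ker\varphi_1\otimes\ker\varphi_1),$$
where $e$ runs over a basis of $Uu_4$. Extend this basis to one of $\ker\varphi_1$, and adjoin $u_1$. Order words of a given length first by the number of letters $u_1$, and then lexicographically with $u_1$ smallest. The leading words $eu_1$ have no overlaps. By the diamond lemma [Be], the words avoiding them form a basis of $A$.

Such a word remains a basis word when a letter of $\ker\varphi_1$ is appended. Thus $A\otimes\ker\varphi_1\to A$ is injective. Since $Uu_4\oplus Uu_3\oplus Uu_2\subset\ker\varphi_1$, the map
$$(A\otimes\Sigma)^3\to A,\qquad(t_1,t_2,t_3)\mapsto\varphi_{1*}t_1+\varphi_{2*}t_2+\varphi_{3*}t_3\tag{4.5}$$
is injective. It remains injective over $K'$ when $\varphi_3$ is replaced by the generic functional $\lambda'$, since a minor which is nonzero at $\varphi_3$ is nonzero generically.

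Now let $h\in\langle Y'\rangle\subset K'\otimes A$ be killed by all $\partial_\varphi$. Using a $K$-linear section, lift it to $\tilde h\in K'\otimes A\otimes E$, also killed by all $\partial_\varphi$. As $h\in(K'\otimes A)Y'$, there is $t\in K'\otimes A\otimes\Sigma$ with $\lambda'_*\tilde h=\lambda'_*t$. Differentiating once and then twice gives
$$\varphi_*\tilde h=\varphi_*t+\lambda'_*\partial_\varphi t,\tag{4.6}$$
$$0=\varphi_*\partial_\psi t+\psi_*\partial_\varphi t+\lambda'_*\partial_\varphi\partial_\psi t.\tag{4.7}$$

Take $(\varphi,\psi)=(\varphi_1,\varphi_2)$ in (4.7). The injectivity just proved gives $\partial_{\varphi_1}t=0$. Next take $\psi=\varphi_1$ and any $\varphi$. We get $\varphi_{1*}\partial_\varphi t=0$, so $\partial_\varphi t=0$. By (4.6), $\varphi_*\tilde h=\varphi_*t$ for all $\varphi$. Hence $\tilde h$ is the image of $t$, and $h=0$. This proves Claim 6, so $G/(z)$ is admissible.

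Finally, the ideal $(y)$ of $G_{j+2}$ is a free Lie algebra, so its homology vanishes in degrees at least 2. By (2.3), it arises from $(z)$ by extensions of scalars and passages to associated graded algebras. Vanishing of homology descends through both operations. ∎

## 5. Subalgebras and derivations

From now on $\mathbb F$ is countable.

*Proof of Theorem 1.1.* Let $\mathfrak F$ be the free Lie algebra on $x,y$, and form the free product
$$G=(D\times B)*\mathfrak F,$$
graded by the degree in $x,y$. With $P=D\times B$, we have $G=P\ltimes\operatorname{Lie}(U(P)x\oplus U(P)y)$. So $G$ is admissible. Let $R$ be the kernel of the map $G\to D$ which kills $B$ and $\mathfrak F$.

We shall construct successive quotients $G^{(0)}=G,G^{(1)},\dots$ by relations in $R$, with the induced filtrations, and integers $1\le N_0<N_1<\cdots$. We require:

- each $\operatorname{gr}G^{(m)}$ is admissible;
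- $G^{(m)}\to G^{(m+1)}$ is injective on $F_{N_m}$.

The basic step is as follows. Let $a,b,c\in R$, and suppose that the images of $a,b$ in $G^{(m)}$ are independent and not both in $B$. Then they are not both in $F_0$. After changing the basis of their span, we may assume that their tops are independent and that the first has positive degree. Apply Theorem 4.1 to these tops, with $n$ larger than $N_m$ and the degree of $c$. Put
$$G^{(m+1)}=G^{(m)}/(w(a,b)-c).\tag{5.1}$$
The relation has top $w(\bar a,\bar b)$. By Lemma 2.3(a), both requirements hold.

List all triples $(a,b,c)\in R^3$ and, in characteristic 0, all pairs $(u,v)\in R^2$ in one sequence. When a triple comes up, perform (5.1) if $a,b$ satisfy the assumption above, and do nothing otherwise. When a pair $(u,v)$ comes up, let $\delta:\mathfrak F\to G^{(m)}$ be the derivation with $\delta x=u$ and $\delta y=v$, and use the following claim.

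**Claim 1.** *Either some $g\in G^{(m)}$ satisfies $[g,x]=u$ and $[g,y]=v$, or there is a step (5.1), with relation $r\in\mathfrak F$, such that $\delta r\ne0$ in $G^{(m+1)}$.*

Let $U=U(G^{(m)})$, and choose $\kappa$ with $u,v\in F_\kappa$. Apply Theorem 4.1 twice to the pair $x,y$. We obtain homogeneous $a,z\in\mathfrak F$ with inert tops, such that
$$\deg a>\kappa+1,\qquad N:=\deg z>\max(N_m,\ \kappa+\deg a+1).$$
For each $c\in\{0,a,[x,a],[y,a]\}$, the relation $z-c$ defines a step (5.1).

Suppose that $\delta(z-c)\in(z-c)$ for all four choices. By (2.3), $\delta(z-c)=f_c\cdot(z-c)$ with $f_c\in F_\kappa U$. Then
$$(f_c-f_0)\cdot z=f_c\cdot c-\delta c\in F_{N-1}.$$
By Lemma 2.3(a), all the $f_c$ equal one element $f$, and $\delta c=f\cdot c$. Using $c=a$ and $c=[x,a]$, we obtain
$$(fx-xf-u)\cdot a=0.$$
The same lemma, applied to $a$, gives $[f,x]=u$ in $U$. Similarly $[f,y]=v$.

Suppose that $f$ has PBW order $s\ge2$. Then its symbol is invariant under $\operatorname{ad}x$ and $\operatorname{ad}y$. In characteristic 0, the partial derivatives of order $s-1$ of the symbol span a nonzero finite-dimensional subspace of $G^{(m)}$, stable under both operators. Take an element of maximal degree in this subspace. Its top is independent of $x$ or of $y$. By Lemma 3.2, one of the two operators raises its degree, a contradiction.

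So $f\in\mathbb F+G^{(m)}$, and Claim 1 follows.

In the first case of Claim 1 we do nothing. In the second we perform that step, and choose $N_{m+1}$ larger than the degree of $\delta r$. Then $\delta r$ stays nonzero in all later quotients.

Let $\hat G$ be the direct limit of the $G^{(m)}$, and let $L$ be the image of $R$. Then $\hat G=D\ltimes L$ and $B\subset L$. Up to degree $N_m$, the algebra $\operatorname{gr}\hat G$ agrees with $\operatorname{gr}G^{(m)}$. So Lemma 3.2 holds in $\operatorname{gr}\hat G$. In particular, $(\operatorname{ad}x)^iy$ has degree $i+1$, and $L/B$ is infinite-dimensional.

**Claim 2.** *$L$ satisfies (i) and is simple.*

If $a,b\in R$ have independent images in $L$, not both in $B$, then the same holds in every $G^{(m)}$. So (5.1) was performed for $(a,b,c)$ for every $c\in R$. This proves (i).

Let $J$ be a nonzero proper ideal of $L$. By (i), either $J\subset B$ or $\dim J=1$. Choose $g\in L\setminus(B+J)$. By (i) again, the subalgebra $J+\mathbb Fg$ equals $L$. This contradicts $\dim L/B=\infty$.

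**Claim 3.** *In characteristic 0, the map $\operatorname{ad}:\hat G\to\operatorname{Der}L$ is bijective.*

By Lemma 3.2, no nonzero element of $\hat G$ commutes with both $x$ and $y$. So the map is injective.

Let $d\in\operatorname{Der}L$, and let $u,v\in R$ represent $dx,dy$. If the second case of Claim 1 had occurred for $(u,v)$, we would have $r=0$ and $dr=\delta r\ne0$ in $L$. So the first case occurred, and $d$ agrees with some $\operatorname{ad}g$ on $x$ and $y$. These generate $L$ by (i), so $d=\operatorname{ad}g$. ∎

*Proof of Theorem 1.2.* Put $L_0=0$. For $\alpha<\omega_1$, let $L_{\alpha+1}$ be given by Theorem 1.1 with $B=L_\alpha$ and $D=0$. At limit ordinals take unions. Every $L_\alpha$ with $\alpha<\omega_1$ has countable dimension. The algebra $L_{\omega_1}$ has dimension $\aleph_1$, and it is simple, being the union of a chain of simple algebras.

For independent $a,b\in L_{\omega_1}$, the least $\alpha$ with $a,b\in L_\alpha$ is a successor. By Theorem 1.1(i), $a$ and $b$ generate $L_\alpha$. So a subalgebra of dimension at least two is a union of members of the chain, and hence is itself a member. ∎

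*Proof of Theorem 1.3.* Start with $G^{(0)}=\mathfrak F$, and list all pairs of homogeneous elements of $\mathfrak F$. If the $m$-th pair is independent in $G^{(m)}$, put $G^{(m+1)}=G^{(m)}/J$. Here $J=(z)$ is given by Theorem 4.1 for this pair, with $n=m+1$. Otherwise put $G^{(m+1)}=G^{(m)}$.

Let $\Gamma$ be the direct limit. It is infinite-dimensional, as above. Every pair of homogeneous elements of $\Gamma$ satisfies a nontrivial Lie relation.

Put $U=U(G^{(m)})$. Since $z$ is inert, its annihilator lies in $JU$. Hence
$$H_1(J,\mathbb F)=J/[J,J]\cong U/JU=U(G^{(m+1)}).$$
Also $H_i(J,\mathbb F)=0$ for $i\ge2$. The Hochschild–Serre spectral sequence now gives
$$H_3(G^{(m+1)},\mathbb F)\cong H_3(G^{(m)},\mathbb F).$$
These groups all vanish, since $G^{(0)}$ is free. Homology commutes with direct limits, so $H_3(\Gamma,\mathbb F)=0$. As $\Gamma$ is positively graded and not free, its global dimension is two. ∎

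## References

[AS] Amayo, R. K. and Stewart, I.: *Infinite-dimensional Lie algebras*, Noordhoff (1974)

[A] Anick, D.: Non-commutative graded algebras and their Hilbert series, J. Algebra **78**, 120–140 (1982)

[Av] Avramov, L.: Free Lie subalgebras of the cohomology of local rings, Trans. Amer. Math. Soc. **270**, 589–608 (1982)

[Be] Bergman, G.: The diamond lemma for ring theory, Adv. Math. **29**, 178–218 (1978)

[B] Block, R.: On torsion-free abelian groups and Lie algebras, Proc. Amer. Math. Soc. **9**, 613–620 (1958)

[Bo] Bokut, L. A.: Embedding Lie algebras into algebraically closed Lie algebras, Algebra i Logika **1** (1962)

[BW] Bumagin, I. and Wise, D.: Every group is an outer automorphism group of a finitely generated group, J. Pure Appl. Algebra **200**, 137–147 (2005)

[DZ] Dokovic, D. and Zhao, K.: Derivations, isomorphisms and second cohomology of generalized Block algebras, Algebra Colloq. **3**, 245–272 (1996)

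[FHT] Félix, Y., Halperin, S. and Thomas, J.-C.: *Rational homotopy theory*, Springer (2001)

[HL] Halperin, S. and Lemaire, J.-M.: Suites inertes dans les algèbres de Lie graduées, Math. Scand. **61** (1987)

[La] Labute, J.: The determination of the Lie algebra associated to the lower central series of a group, Trans. Amer. Math. Soc. **288**, 51–57 (1985)

[M] Mathieu, O.: Weakly Noetherian Lie algebras and the Sierra–Walton conjecture, arXiv:2605.18116

[Ob] Obraztsov, V. N.: An embedding theorem for groups and its corollaries, Mat. Sb. **180** (1989)

[Ol] Olshanskii, A. Yu.: *Geometry of defining relations in groups*, Kluwer (1991)

[R] Rinehart, G.: Differential forms on general commutative algebras, Trans. Amer. Math. Soc. **108**, 195–222 (1963)

[Sh] Shelah, S.: On a problem of Kurosh, Jónsson groups, and applications, in *Word problems II*, North-Holland, 373–394 (1980)

[St] Stafford, J. T.: Module structure of Weyl algebras, J. London Math. Soc. (2) **18**, 429–442 (1978)

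[S] Su, Y.: Derivations and structure of the Lie algebras of Xu type, Manuscripta Math. **105**, 483–500 (2001)

[Xu] Xu, X.: Generalizations of Block algebras, Manuscripta Math. **100**, 489–518 (1999)

[Z1] Zusmanovich, P.: On the utility of Robinson–Amitsur ultrafilters, arXiv:0911.5414

[Z2] Zusmanovich, P.: On Lie $p$-algebras of cohomological dimension one, arXiv:1601.00352
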